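# Transitive cylindric billiards are ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the billiard in a flat torus from which finitely many spherical cylinders have been removed. We prove the Erdőtarcsa conjecture of Simányi and Szász: the flow is ergodic if and only if the base spaces of the cylinders admit no orthogonal splitting. In that case it is completely hyperbolic and weakly mixing. Nothing is assumed about the radii, the positions or the corners. As a consequence, any number $N\ge2$ of equal-sized hard balls with arbitrary masses in a rectangular box form an ergodic system, on every component of the configuration space whose collision graph is connected.

## 1. Introduction

Sinai's version [Sin(1963)] of Boltzmann's ergodic hypothesis predicts that a gas of finitely many elastic hard balls has no invariant sets other than those forced by the conservation laws. On a flat torus this is now a theorem. Simányi and Szász [S-Sz(1999)] proved complete hyperbolicity for almost every choice of the masses and of the size of the torus. Simányi removed the exceptional parameters in [Sim(2002)], and then established ergodicity in [Sim(2003)], [Sim(2004b)], [Sim(2009)] and [Sim(2013)].

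Much less is known in a container with reflecting walls. Ergodicity has been proved for two balls ([Sim(1999)], [B-T(2004)]). For an arbitrary number of balls in a box, Smirnov [Sm(2026)] has recently shown that every first integral polynomial in the momenta is a function of the energy.

Both models are *cylindric billiards*, a class introduced by Szász [Sz(1993)]. In [S-Sz(2000)] a linear algebraic condition, transitivity, was shown to be necessary for their ergodicity and was conjectured to be sufficient. This is the *Erdőtarcsa conjecture*. Apart from hard balls on tori, it has been verified for orthogonal cylinders [Sz(1994)], for some further families [B(1999)], and for systems in which any two base spaces meet nontrivially [Sim(2004a)]. Complete hyperbolicity alone is known under a stronger condition called transverseness [Sim(2002)]. The purpose of this paper is to prove the conjecture.

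We now describe the model. Let $\mathbb T^d=\mathbb R^d/\mathcal L$, $d\ge2$, be a flat torus. We are given finitely many distinct cylinders
$$C_i=\{q\in\mathbb T^d:\ \operatorname{dist}(q,a_i+A_i)<r_i\}.$$
The *generator space* $A_i$ is a lattice subspace, i.e. it is spanned by vectors of $\mathcal L$. The *base space* $L_i=A_i^\perp$ has dimension at least two. The cylinders may cross or touch each other and themselves.

The configuration space $\mathbf Q$ is any connected component of $\mathbb T^d\setminus\bigcup\overline{C_i}$. The billiard flow $S^t$ acts on $\mathbf Q\times\mathbb S^{d-1}$ and preserves the Liouville measure. We call $C_i$ *visible* if some point of $\partial\mathbf Q$, lifted to $\mathbb R^d$, lies on a lift of $\partial C_i$ and on no other lifted cylinder. Only visible cylinders affect the motion.

A family of subspaces is *transitive* if there is no nontrivial orthogonal splitting of $\mathbb R^d$ with each member contained in one of the two summands. Equivalently, the members span $\mathbb R^d$ and their non-orthogonality graph is connected. By [S-Sz(2000)], it is also equivalent that the groups $SO(L_i)$ generate a group transitive on the sphere. A set of cylinders is transitive if its base spaces are, and the billiard is transitive if its set of visible cylinders is.

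**MAIN THEOREM.** *A transitive cylindric billiard flow is completely hyperbolic and weakly mixing. A non-transitive one is not ergodic.*

**COROLLARY 1.** *Let $N\ge2$ balls with a common radius and arbitrary masses move in a rectangular box in $\mathbb R^\nu$, $\nu\ge2$. Fix a component of the configuration space, and join two balls by an edge if they can collide in it. If this graph is connected, then the flow at fixed energy is completely hyperbolic and weakly mixing. This is so, in particular, whenever the configuration space is connected.*

**COROLLARY 2.** *For $N\ge2$ balls with arbitrary masses and radii on a flat torus of dimension $\nu\ge2$, the flow, after the standard reductions, is completely hyperbolic and weakly mixing on every component of the configuration space.*

*Note* 1. It is customary to assume that the corners of $\mathbf Q$ are nondegenerate, which excludes certain radii. We do not need this assumption.

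*Note* 2. For nondegenerate corners, the results of [C-H(1996)] and [O-W(1998)] upgrade our conclusion to the Bernoulli property, as they do for hard balls on a torus. We do not claim this upgrade for degenerate corners.

The proof is an induction on $d$. Its division into an algebraic part, a local ergodic theorem and an avoiding theorem is that of Krámli, Simányi and Szász [K-S-Sz(1991)], but each part is carried out differently.

1. Non-sufficient orbits with a rich collision sequence have codimension at least two (Key Lemma 3.1). This is the real counterpart of the statement proposed in Section 6 of [S-Sz(1999)]. We obtain it by differentiating the neutral space, which leads to a lemma in symplectic linear algebra.
2. In place of stable manifolds we use stable vector fields whose divergence is a finite measure (Main Lemma 4.1). They give local ergodicity without the Chernov–Sinai Ansatz.
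3. The same fields show that almost no point of a suitably inclined hypersurface can avoid a cylinder forever (Theorem 6.3).

Several ingredients are borrowed. The summation over returns in Section 4 goes back to the tail bound of Sinai and Chernov [S-Ch(1987)]; see also [K-S-Sz(1990)]. The Ansatz was removed for planar billiards by Chernov and Simányi [Ch-Sim(2010)], and a multidimensional removal was proposed in the preprint [Sim(2010)], which we do not use. The monotone quadratic form is that of [L-W(1995)]. Its use on the normals of exceptional hypersurfaces, and the neutral variations of the velocity, come from [Sim(2002)], [Sim(2004a)] and [Sim(2013)]. The unfolding of the box follows [Sim(1999)].

Section 2 collects the prerequisites. Section 3 proves the Key Lemma, Section 4 constructs the stable fields, and Sections 5 and 6 apply them. Section 7 proves the Main Theorem, and Section 8 contains some remarks.

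## 2. Prerequisites

We allow all speeds and put $\mathbf M=\mathbf Q\times(\mathbb R^d\setminus\{0\})$, with the invariant Lebesgue measure $dx$. Functions on the unit tangent bundle are extended homogeneously with degree zero. In estimates the speed stays in a compact subinterval of $(0,\infty)$, and $C$ denotes constants. We write $X=(v,0)$ for the generator of the flow and $\mathcal H$ for the $(2d-1)$-dimensional Hausdorff measure. A set is *negligible* if it is covered by countably many analytic submanifolds of codimension at least two.

An orbit becomes *singular* when it touches a cylinder tangentially or hits a point common to two lifted cylinders. We follow it no further.

Regular collisions do not accumulate in finite time (cf. [B-F-K(1998)]). Indeed, suppose that a unit speed orbit has collisions accumulating at time $t^*$ and position $q^*$. Near $t^*$ it only hits cylinders whose closure contains $q^*$. By convexity, $\langle v,q-q^*\rangle$ has nonnegative jumps. It has derivative $1$ between them and tends to $0$, so it is at most $-(t^*-t)$. Hence $|q-q^*|=t^*-t$ and the path is straight, a contradiction.

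### Jacobi fields and sufficiency

In free flight a tangent vector $\zeta=(u,\eta)=(\delta q,\delta v)$ evolves by $\dot u=\eta$, $\dot\eta=0$. Consider a regular collision with incoming velocity $v$, at a cylinder with data $A,L,r$. Let $n$ be the outer unit normal, $c=-\langle v,n\rangle>0$, $R$ the reflection, and $P$ the projection onto $L$. The variations $t'$ of the collision time and $n'$ of the normal, and the outgoing vector, are given by

$$t'=\frac{\langle u,n\rangle}{c},\quad rn'=P(u+t'v),\quad (u^+,\eta^+)=(Ru,\,R(\eta+\Theta u)),\quad \langle\Theta u,u\rangle=2cr|n'|^2.\tag{2.1}$$

The symmetric operator $\Theta\ge0$ has kernel $A+\mathbb Rv$ and range $K=L\cap v^\perp$, and $\|\Theta\|\le C|Pv|^2/c$. To *unfold* a segment is to undo the reflections, so that $v$ becomes constant and $u$ continuous. Put

$$\omega(\zeta,\zeta')=\langle u,\eta'\rangle-\langle\eta,u'\rangle,\qquad \mathcal Q(\zeta)=\langle u,\eta\rangle .\tag{2.2}$$

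Both $\omega$ and $\langle\eta,v\rangle$ are conserved, and $\frac d{dt}|u|^2=2\mathcal Q$. The increment of $\mathcal Q$ along a segment is the *energy* $\int|\eta|^2dt+\sum\langle\Theta_ju,u\rangle\ge0$. A Jacobi field is *transversal* if $u,\eta\perp v$.

Let $W$ be the sum of the unfolded spaces $K_j$ of a segment. The *neutral space* is $\mathcal N=W^\perp$. The fields of zero energy are the $(w,0)$ with $w\in\mathcal N$. For such a $w$, at the $j$th collision we have $P_jw=\alpha_jP_jv$, and $\alpha_j$ is called the *advance*. The segment is *sufficient* if $\mathcal N=\mathbb Rv$.

### Hypersurfaces

The *characteristic vector* $\xi$ of a hypersurface $\Sigma\subset\mathbf M$ is defined, up to a factor, by $T\Sigma=\ker\omega(\xi,\cdot)$. It is transported as a Jacobi field. We call $\Sigma$ *positive* if $\mathcal Q(\xi)>0$ and *negative* if $\mathcal Q(\xi)<0$. Forward images of positive hypersurfaces are positive.

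**LEMMA 2.3.** *Up to a negligible set, the points with singular future are covered by countably many negative analytic hypersurfaces. Hence they meet any $C^1$ hypersurface with $\mathcal Q(\xi)\ge0$ in an $\mathcal H$-null set.*

*Proof.* Up to a negligible set, the first singularity is a tangency, or a hit on a smooth $(d-2)$-dimensional edge not tangent to $v$. At that moment every vector $(0,\eta)$ is tangent to the hypersurface of singular lines, so $\xi=(0,\eta_0)$ with $\eta_0\neq0$. Thus $\mathcal Q(\xi)<0$ at all earlier times. Two hypersurfaces on which $\mathcal Q(\xi)$ has different signs are transversal. □

### Curvature operators

Along a regular segment $[0,t]$, the fields with $\eta(t)=0$ form at time $0$ a graph $\eta=-B_tu$, where $B_t$ is symmetric with kernel $\mathcal N$. The fields with $u(t)=0$ form a graph $\eta=-\tilde B_tu$. The classical estimates for Sinai's continued fractions [Sin(1979)], [S-Ch(1987)] read

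$$0\le B_t\le B_{t'}\le\tilde B_t\le B_t+1/t\qquad(t\le t').\tag{2.4}$$

For a nonsingular future put $B^+=\lim B_t$, and let $\Lambda^+$ be the graph of $-B^+$. It is Lagrangian, and $\mathcal Q\le0$ on it. The past gives $B^-\ge0$ and its graph $\Lambda^-$. Every statement below has a time-reversed version, with "positive" and "negative" exchanged.

### Sub-billiards

Let $I$ be a non-transitive set of visible cylinders, possibly empty. The components $I_a$ of its non-orthogonality graph span mutually orthogonal spaces $E_a$ of dimension less than $d$. Write
$$\mathbb R^d=E_0\oplus\bigoplus_aE_a,\qquad v=v_0+\sum_av_a.$$
Keeping only the cylinders of $I$ gives a flow $S_I^t$ on a component $\mathbf Q_I\supset\mathbf Q$.

Since $E_a^\perp=\bigcap_{I_a}A_i$ is a lattice subspace, $\mathbb T^d$ projects onto a torus with tangent space $E_a$. The flow $S_I^t$ projects to a transitive cylindric billiard on that torus, which we call a *factor*. Locally $S_I^t$ is the product of its factors and of free motion in $E_0$.

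The first integrals $p=(v_0,(|v_a|^2/2)_a)$ have level sets $M_p$; we only consider those with all $v_a\ne0$. The Hamiltonian vector fields of the components of $p$ span $\mathcal N_I\times\{0\}$, where
$$\mathcal N_I=E_0\oplus\bigoplus_a\mathbb Rv_a.$$
The full transitive billiard is included in this notation, as a system with one factor and $E_0=0$.

*Definition* 2.5. A point is *$I$-good* if, in every factor, its forward orbit is nonsingular and contains a sufficient segment. For the full system we simply say *good*.

## 3. Richness implies sufficiency outside codimension two

A collision sequence is *rich* if it consists of $7^d$ consecutive blocks, the cylinders of each block forming a transitive set.

**KEY LEMMA 3.1.** *In any cylindric billiard, the initial points of rich, regular, non-sufficient segments form a negligible set.*

In this section $L_j,A_j,P_j,R_j,K_j$ belong to the $j$th collision, and a superscript $j$ marks values just after it.

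*Proof.* **1. Seven intervals.** Cut a rich non-sufficient sequence into seven intervals with equally many blocks. If one of them has a smaller space $W$ than the whole sequence, repeat the procedure with that interval. The dimension drops fewer than $d$ times. So we reach seven consecutive intervals $\mathcal J_1,\dots,\mathcal J_7$, each containing a block, all with the same $W$, and with $\dim W\le d-2$. Discard the other collisions.

Fix the lifted cylinders, the subdivision and $\dim W$. The initial points with the above property form a locally semialgebraic set $\mathcal X$, and it suffices to show that $\dim\mathcal X\le2d-2$. Suppose instead that a relatively open subset $J\subset\mathcal X$ is an analytic manifold of dimension at least $2d-1$. We shall shrink $J$ freely.

Let $w\in\mathcal N$ and let $s$ be small. The unfolded line from $q$ with velocity $v+sw$ meets $q+t_jv+A_j$ at time $t_j/(1+s\alpha_j)$. Thus the orbit of $(q,v+sw)$ has the same normals as that of $(q,v)$. It also has the same unfolded $K_j$, because $A_j+\mathbb R(v+sw)=A_j+\mathbb Rv$. Therefore

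$$(0,w)\in TJ\quad\text{for all }w\in\mathcal N.\tag{3.2}$$

**2. Differentiating a neutral vector.** Choose an analytic section $w$ of $\mathcal N$ over $J$, nowhere parallel to $v$. We may assume that each difference $\alpha_j-\alpha_k$ of its advances vanishes either everywhere or nowhere on $J$. For $\zeta\in TJ$, let $z^j$ be the derivative of $w^j=R_j\cdots R_1w$ along $\zeta$.

Differentiating $P_jw^{j-1}=\alpha_jP_jv^{j-1}$ shows that $z^{j-1}-\alpha_j\eta^{j-1}\perp K_j$. The variation of $R_j$ factors through $P_j$, so $(\delta R_j)w^{j-1}=\alpha_j(\delta R_j)v^{j-1}$. After unfolding we get

$$z^{j-1}-\alpha_j\eta^{j-1}\perp K_j,\qquad z^j-z^{j-1}=\alpha_j(\eta^j-\eta^{j-1}),\qquad \eta^j-\eta^{j-1}\in K_j.\tag{3.3}$$

The space $W\oplus W$ is invariant under the unfolded Jacobi equation. Choose a hyperplane $H$ of $W\oplus W$ contained in $TJ$, and restrict $\zeta$ to $H$. Replace $z^j$ by its projection onto $W$. This preserves (3.3).

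**LEMMA 3.4.** *At each point of $J$, one of the intervals $\mathcal J_1,\mathcal J_3$ has the following property: if $j,k$ belong to it and $\alpha_j\neq\alpha_k$, then the unfolded spaces $K_j$ and $K_k$ are orthogonal.*

*Proof.* Give $W\oplus W$ its standard symplectic form $\Omega$. Define $\Phi_j:H\to W\oplus W$ by $\Phi_j\zeta=(\eta^j,z^j)$. Let $\mathcal I_j$ be its image and $N_j$ its kernel, and put
$$G_j=\{(y,\alpha_jy):y\in K_j\}.$$
By (3.3), the isotropic space $G_j$ is $\Omega$-orthogonal to $\mathcal I_{j-1}$, and $\Phi_j-\Phi_{j-1}$ takes values in $G_j$. Hence the form $\Phi_j^*\Omega$ on $H$ does not depend on $j$. Its kernel $F$ has odd dimension $2e+1$, since $\dim H$ is odd.

We have $N_j\subset F$, $\Phi_j(F)=\mathcal I_j\cap\mathcal I_j^\Omega$ and $\dim\mathcal I_j^\Omega=\dim N_j+1$. Therefore $2e+1-\dim N_j\le\dim N_j+1$. In other words, $\dim N_j\ge e$, with equality exactly when $\mathcal I_j^\Omega\subset\mathcal I_j$.

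Suppose that all the collisions of $\mathcal J_2$ lie between the states $j$ and $j'$. A field in $N_j\cap N_{j'}$ has zero energy between these states. It is thus neutral and lies in $W\oplus W$, so it vanishes. Hence $\dim N_j+\dim N_{j'}\le2e+1$. It follows that $\dim N_j=e$ either for all states of $\mathcal J_1$ or for all states of $\mathcal J_3$, including the states at both ends.

On that interval $G_j\subset\mathcal I_{j-1}^\Omega\subset\mathcal I_{j-1}$. So $\mathcal I_j\subset\mathcal I_{j-1}$, and the two have equal dimension. Thus $\mathcal I_j=\mathcal I$ is constant, and all the $G_j$ lie in the isotropic space $\mathcal I^\Omega$. This says that $(\alpha_j-\alpha_k)\langle y,y'\rangle=0$ for $y\in K_j$ and $y'\in K_k$. □

**3. An equation on velocities.** Shrink $J$ so that the same interval serves at all its points. This interval contains $j<k$ with $\alpha_j\ne\alpha_k$ and $L_j\not\perp L_k$. Otherwise, by transitivity, all its advances would equal one number $\alpha$. Then $w-\alpha v$ would lie in every $A_j$ of the interval, and $w=\alpha v$.

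Choose such a pair with $k-j$ minimal. Let $E$ be the span of the $L_i$ with $j\le i<k$ and $\alpha_i=\alpha_j$. Among the reflections $R_i$ with $j<i<k$, let $U$ be the ordered product of those with $\alpha_i=\alpha_j$, and $U'$ the ordered product of the others. By minimality, $U'$ fixes $E$ pointwise, $U$ fixes $E^\perp$ and $L_k$ pointwise, and $v^{k-1}=UU'v^j$. Put
$$y=U'v^j=P_Ev^j+P_{E^\perp}v^{k-1}.$$
Just before the $k$th collision, the transported $K_j$ is $U(L_j\cap y^\perp)$, while $K_k=U(L_k\cap y^\perp)$. So Lemma 3.4 gives
$$L_j\cap y^\perp\ \perp\ L_k\cap y^\perp .$$

Take non-orthogonal two-planes $\Pi\subset L_j$ and $\Pi'\subset L_k$. Let $Y,Y'$ be the skew operators generating their rotations. Then $\langle Yy,Y'y\rangle=0$ on $J$.

This quadratic form in $y$ is not zero. Otherwise $Y'$ anticommutes with $Y$, hence commutes with $Y^2=-P_\Pi$ and preserves $\Pi$. On $\Pi$ it is then a multiple of $Y$ anticommuting with $Y$. So $Y'\Pi=0$, contrary to $\Pi\not\perp\Pi'$.

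Between the collisions $j$ and $k$ the dynamics is a product of dynamics in $E$ and in $E^\perp$. Hence $x\mapsto y$ is a submersion. It follows that $J$ is a hypersurface and that, after shrinking, its conormal has the form $\langle a,dy\rangle$.

On this stretch its characteristic vector is therefore $\xi=\xi'+\xi''$. Here $\xi'$ lives in $E$ and equals $(P_Ea,0)$ just after collision $j$. The field $\xi''$ lives in $E^\perp$ and equals $(P_{E^\perp}a,0)$ just before collision $k$. By monotonicity, $\mathcal Q(\xi)\le0$ just after collision $j$, and $\mathcal Q(\xi)\ge0$ just before collision $k$.

**4. Conclusion.** Apply the same argument to $\mathcal J_5,\mathcal J_6,\mathcal J_7$. We find that $\mathcal Q(\xi)\ge0$ at some time before $\mathcal J_4$, and $\mathcal Q(\xi)\le0$ at some time after it. So $\xi$ has zero energy on $\mathcal J_4$, and $\xi=(w',0)$ with $0\ne w'\in\mathcal N$. But then $\omega(\xi,(0,w'))\ne0$, contradicting (3.2). □

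Applying the Key Lemma to the full system, or to each factor, we obtain:

**COROLLARY 3.5.** *Outside a negligible set, the following holds for points $x$ with nonsingular future. If the cylinders hit infinitely often form a transitive set, then the orbit has arbitrarily late sufficient segments. If the orbit hits only the cylinders of a non-transitive set $I$, each infinitely often, then $x$ is $I$-good.*

## 4. Stable vector fields and their divergence

Let $I$ be non-transitive or the full system, let $x_0\in\mathbf M$ be $I$-good, and let $V\subset\mathbf M$ be a small product neighbourhood of $x_0$. All orbits in this section are orbits of $S_I^t$.

In each factor add *transparent walls*: a periodic family of hyperplanes that misses $V$ and cuts the space into fundamental parallelepipeds. An *event* is a collision or a wall crossing. Let $V^\ell\subset V$ be the set of points that, in every factor, reach and pass the $\ell$th event without meeting a singularity. Here a point common to a wall and another wall or a cylinder also counts as singular. Lemma 2.3 holds for these singularities too. The set $V^\ell$ is open, semialgebraic and of full measure.

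Let $v^\ell(x)$ be the velocity formed from $v_0$ and the velocities after the $\ell$th event in each factor. Let $T_\ell(x)$ be the earliest of the times of these events. The level sets of $v^\ell$ have tangent spaces spanned by
$$Z_j^\ell=(e_j,-B^\ell e_j),\qquad j=1,\dots,d,$$
where $(e_j)$ is an orthonormal basis and $B^\ell$ is the direct sum of the corresponding curvature operators, with zero on $E_0$.

Given smooth functions $\phi_1,\dots,\phi_{d-1}$, define a vector field $Z^\ell$ by
$$Z^\ell\phi_d=\det(Z_j^\ell\phi_k)_{j,k=1}^d\quad\text{for all }\phi_d.$$
Replacing $B^\ell$ by $B^+$ gives a field $Z$, which we call a *stable field*. It lies in $\Lambda^+$ and annihilates $\phi_1,\dots,\phi_{d-1}$. The fields $Z_j=(e_j,-B^+e_j)$ are examples.

By (2.4) these fields are uniformly bounded. If $x$ has a nonsingular future in every factor, then $Z^\ell(x')\to Z(x)$ as $x'\to x$ and $\ell\to\infty$. In particular $Z$ is continuous at such points.

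**MAIN LEMMA 4.1.** *Let $V$ be small enough. For every stable field there are a function $b\in L^1(V)$ and a finite measure $\kappa\ll\mathcal H$ on $V$, carried by countably many negative analytic hypersurfaces, with the following property. For all large $\ell$ and all $\psi\in C^1(V^\ell)$ with $\psi$ and $Z^\ell\psi$ bounded,*

$$\big|\operatorname{div}(\psi Z^\ell)-Z^\ell\psi\big|\le|\psi|\,b\,dx+\|\psi\|_\infty\,\kappa\tag{4.2}$$

*as measures on $V$. Here $Z^\ell\psi$ is the pointwise derivative.*

*Proof.* We bound the flux of $Z^\ell$ through $V\setminus V^\ell$ by $\kappa$, and its pointwise divergence by $b$. The Gauss–Green formula on the semialgebraic set $V^\ell$ then gives (4.2). Both quantities will be sums of contributions from the factors. So we treat a single factor, and write $d$ for its dimension.

**1. Contraction.** Choose $0<\tau_0<T_0$ and $V$ such that, for $x\in V$, there is no event in $[0,\tau_0]$ and the segment $[0,T_0]$ is regular and sufficient. We may assume that every transversal field has energy at least $\epsilon|\zeta(0)|^2$ on $[\tau_0,T_0]$.

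If such a field has $\mathcal Q\le0$ on $[0,T_0]$, then $\mathcal Q\le-\epsilon|u(0)|^2$ on $[0,\tau_0]$. Hence $|u(T_0)|^2\le(1-2\epsilon\tau_0)|u(0)|^2$. Put $m(x,t)=\int_0^t1_V(S^sx)\,ds$. Iterating, we find $\varrho>0$ such that

$$|u(t)|\le Ce^{-\varrho m(x,t)}|u(0)|\quad\text{for transversal fields with }\mathcal Q\le0\text{ on }[0,t].\tag{4.3}$$

Since $m(S^{-t}y,t)=\int_0^t1_V(S^{-s}y)\,ds$, we have for every $y$

$$\int1_V(S^{-t}y)\,e^{-\varrho m(S^{-t}y,t)}\,dt\le1/\varrho,\tag{4.4}$$

the integral being taken over the $t>0$ for which the backward orbit is regular.

**2. The flux.** Let $\mathcal S$ be the set of singular phase points, with incoming velocities. It is bounded and semialgebraic of dimension at most $2d-2$. Up to a closed set of lower dimension, $V\setminus V^\ell$ consists of hypersurfaces $\Sigma$ parametrized by $x=S^{-t}y$, where $y\in\mathcal S$ is the first singularity of $x$.

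Let $\zeta$ be a limit of $Z^\ell(x')$ as $x'\to x$. Its Jacobi field along the orbit of $x$ has $\mathcal Q\le0$ on $[0,t)$. The flow preserves volume, so the flux element of $\zeta$ through $\Sigma$ may be computed at $y$. By the proof of Lemma 2.3, $X$ and all vectors $(0,\eta)$ are tangent there to the image of $\Sigma$. The flux element is therefore at most $|v||u^\perp(t)|\,d\mathcal H^{2d-2}(y)\,dt$, where $u^\perp$ is the component of $u$ orthogonal to $v$.

By (4.3) we may take for $\kappa$ the image under $(y,t)\mapsto S^{-t}y$ of
$$C\,1_V(S^{-t}y)\,e^{-\varrho m(S^{-t}y,t)}\,d\mathcal H^{2d-2}(y)\,dt,$$
restricted to the hypersurface parts. It is independent of $\ell$, and finite by (4.4).

**3. A formula for the divergence.** Fix $x\in V^\ell$ with nonsingular orbit, and let $t_j$ be the collision times among the first $\ell$ events. Let $\Lambda^s$ consist of the fields with $\eta=0$ after the $\ell$th event, and $\Lambda^u$ of those with $u(0)=0$. These spaces are complementary, because $\mathcal Q>0$ at positive times on $\Lambda^u\setminus\{0\}$.

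Thus $D=\det(\partial v^\ell/\partial v)\neq0$, and $(q,v^\ell)$ are local coordinates. In these coordinates $Z_j^\ell=\partial/\partial q_j$, the field $Z^\ell$ is divergence free by the cofactor identity, and $dx=|D|^{-1}dq\,dv^\ell$. Hence
$$\operatorname{div}Z^\ell=-Z^\ell\log|D|.$$
The identity $\operatorname{div}X=0$ gives $X\log|D|=-\operatorname{tr}B^\ell$, which is bounded. It remains to estimate $\zeta\log|D|$ for bounded transversal $\zeta\in\Lambda^s$.

Near $x$ the flow is a composition of linear free flights of fixed duration and of collision maps
$$\Psi(q,v)=(q-t\Delta,\ v+\Delta),\qquad \Delta=2cn.$$
Here $t$ is the signed time to the collision, and it vanishes on the reference orbit. Put
$$\mathcal T(\zeta_1,\zeta_2,\zeta_3)=\omega\big(D\Psi\,\zeta_3,\ D^2\Psi(\zeta_1,\zeta_2)\big).$$
The rule $\delta\log\det M=\operatorname{tr}(M^{-1}\delta M)$ gives

$$\zeta\log|D|=\sum_j\sum_{i=1}^d\mathcal T_j(\zeta,\zeta_i^u,\zeta_i^s).\tag{4.5}$$

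For each $j$ we may use any bases of $\Lambda^u,\Lambda^s$ with $\omega(\zeta_i^s,\zeta_{i'}^u)=\delta_{ii'}$.

We compute $\mathcal T$. Let the subscripts $1,2,3$ denote derivatives along $\zeta_1,\zeta_2,\zeta_3$, and write $[12]=\langle\eta_1^+,\eta_2^+\rangle-\langle\eta_1,\eta_2\rangle$. We claim that

$$\mathcal T=\sum_{\rm cyclic}\big(2r\,c_1\langle n_2,n_3\rangle+t_1[23]\big).\tag{4.6}$$

Indeed, by definition
$$\mathcal T=\langle u_3^+,\Delta_{12}\rangle+\langle\eta_3^+,\,t_{12}\Delta+t_1\Delta_2+t_2\Delta_1\rangle.$$
Put $e=t_1\eta_2+t_2\eta_1$. Differentiate the relations $rn=P(q+tv)+{\rm const}$, $|n|=1$, $|v^+|=|v|$ and $c=\langle v^+,n\rangle$. This gives
$$rn_{12}=P(t_{12}v+e),\qquad ct_{12}=r\langle n_1,n_2\rangle+\langle n,e\rangle,\qquad Pu_3^+=rn_3-t_3Pv^+,$$
$$\langle v^+,\Delta_{12}\rangle=-[12],\qquad c_3=\langle\eta_3^+,n\rangle+\langle v,n_3\rangle.$$
Hence
$$\langle u_3^+,\Delta_{12}\rangle=t_3[12]+2r\big(c_1\langle n_2,n_3\rangle+c_2\langle n_1,n_3\rangle\big)+2c\langle n_3,t_{12}v+e\rangle.$$
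The terms of $\mathcal T$ containing $t_{12}$ add up to $2cc_3t_{12}=2rc_3\langle n_1,n_2\rangle+2c_3\langle n,e\rangle$. What remains is
$$\langle\Delta_3,e\rangle+\langle\eta_3^+,t_1\Delta_2+t_2\Delta_1\rangle=t_1[23]+t_2[13].$$
This proves (4.6).

**4. The estimate at one collision.** Take $(tv,v)/|v|^2$ and $(v,0)$ as one pair of basis vectors in (4.5). By (4.6) this pair contributes nothing, since $\langle\eta,v\rangle$ is conserved. The other pairs are taken transversal.

At time $t_j$ the two spaces are graphs $\eta=B^uu$ and $\eta=-B^su$, with $B^u,B^s\ge0$. The unfolded sum $B^u+B^s$ does not change at the collision. Give $\zeta_i^u$ and $\zeta_i^s$ the same position component $\bar u_i$ at $t_j$, where the $\bar u_i$ are orthonormal for $B^u+B^s$. Then $|\mathcal Q|\le1$ for these fields on both sides of the collision.

Define a function on collisions by
$$\beta=c^{-1}+\|B^+\|+\|B^-\|,$$
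with $B^+$ taken just after the collision and $B^-$ just before it. By (2.4) and $t_j\ge\tau_0$, we have $\|B^u\|,\|B^s\|\le C\beta$ on both sides.

Let $\zeta_1,\zeta_2,\zeta_3$ be the three fields in a term of (4.5). Let $\mathcal E_k$ be the larger of the two values of $|\mathcal Q(\zeta_k)|$ at the collision. Then $\langle\Theta u_k,u_k\rangle\le\mathcal E_k$ and $|\eta_k^\pm|^2\le C\beta\mathcal E_k$. Using (2.1) and $2c_k=\langle\eta_k^+-\eta_k,n\rangle$, we get
$$|n_k|^2\le C\mathcal E_k/c,\qquad |c_k|^2\le C\beta\mathcal E_k,\qquad |t_k||Pv|\le|u_k|+r|n_k|,$$
$$|[kk']|\le C|Pv|\,(\beta\mathcal E_k\mathcal E_{k'}/c)^{1/2}.$$
Consequently

$$|\mathcal T|\le C\beta^{1/2}c^{-1}\sum_{\rm cyclic}\big(|u_1|+\mathcal E_1^{1/2}\big)(\mathcal E_2\mathcal E_3)^{1/2}.\tag{4.7}$$

Choose $s\in[0,t_j-T_0]$ with $S^sx\in V$, within one unit of the supremum of such times. If $t_j\le T_0$, take $s=0$. Put $\theta=t_j-s\ge\tau_0$ and $m=m(x,t_j)$, so that $m\le m(x,s)+T_0+1$.

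For $\zeta_1=\zeta$, the estimate (4.3) and the monotonicity of $\mathcal Q$ give
$$|u_1|\le|u(s)|\le Ce^{-\varrho m},\qquad 2\theta\mathcal E_1\le|u(s)|^2.$$
For $\zeta_i^u$ we have $0\le\mathcal Q\le1$ on $[0,t_j]$. So its position at time $s$ is bounded, by the energy inequality of step 1 or because $s=0$. Hence $|u_2|^2=|u_3|^2\le C\theta$, while $\mathcal E_2,\mathcal E_3\le1$.

The powers of $\theta$ cancel in (4.7). We obtain
$$|\operatorname{div}Z^\ell|\le b(x):=C+C\sum_je^{-\varrho m(x,t_j)}\,(\beta^{1/2}c^{-1})(S^{t_j}x),$$
where the sum is now over all future collisions.

**5. Integrability.** The collision map $F$ preserves $d\mu_\partial=c\,d\sigma(q)\,dv$, where $\sigma$ is the area on $\partial\mathbf Q$, and $dx=d\mu_\partial\,dt$. By (4.4) it suffices to prove that $\int\beta^{1/2}c^{-1}d\mu_\partial<\infty$. The term $c^{-3/2}$ is integrable. By time reversal, only $\|B^+\|^{1/2}c^{-1}$ remains.

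Let $\tau$ be the free flight time after a collision. Let $B_{(k)}$ be the post-collision operator of the front that is flat after $k$ further collisions. In free flight $\dot B=B^2$, so
$$\operatorname{tr}B_{(k+1)}+\tau\|B_{(k+1)}\|^2\le(\operatorname{tr}B_{(k)}+\operatorname{tr}\Theta)\circ F.$$
Here $B_{(0)}=0$, the $B_{(k)}$ increase to $B^+$, and $\operatorname{tr}\Theta\le C/c$ is integrable. Integrating and letting $k\to\infty$ gives $\int\tau\|B^+\|^2d\mu_\partial<\infty$. By Hölder's inequality,
$$\int\|B^+\|^{1/2}c^{-1}d\mu_\partial\le\Big(\int\tau\|B^+\|^2d\mu_\partial\Big)^{1/4}\Big(\int(\tau c)^{-1/3}d\sigma\,dv\Big)^{3/4}.$$

Now $C\tau$ is at least the distance from $q$ to the other lifted cylinders, and $c^{-1/3}$ is integrable in $v$. So it suffices to show that $|h|^{-1/3}$ is locally integrable on the surface of one lifted cylinder, where $h$ is the signed distance to another.

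At a zero of $h$ on that surface, either its gradient or its Hessian along the surface is nonzero. Otherwise the two cylinders would have the same outer normal and the same second fundamental form $r^{-1}P_{L\cap n^\perp}\ne0$, and would coincide. Thus $\{|h|<\epsilon\}$ locally has area $O(\epsilon^{1/2})$, and the integral converges. □

A *test function* is a smooth $g(q,v)$ that vanishes near $\partial\mathbf Q_I$ and near the walls. For $\lambda\in\mathbb R$ put
$$A_T^\ell g(x)=\frac1T\int_0^{\min(T,T_\ell)}e^{-\mathrm i\lambda|v|t}\,g(S_I^tx)\,dt,$$
and let $A_Tg$ be the same average without truncation. The integrand vanishes near every event, so $A_T^\ell g$ is smooth on $V^\ell$.

**LEMMA 4.8.** *Write $Z^\ell=Z'+(w,0)$, where $w$ is the projection of the position component onto $\mathcal N_I$. Then $Z'A_T^\ell g$ is bounded for $T\ge1$, and tends to $0$ almost everywhere as $T\to\infty$, uniformly in $\ell$.*

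*Proof.* The field $Z'$ is transversal in each factor. By (4.3) and $\int|\eta|^2dt\le|\mathcal Q(Z')|$,
$$|Z'A_T^\ell g|\le\frac CT\sum_a\int_0^Te^{-\varrho m_a(x,t)}dt+CT^{-1/2},$$
where $m_a$ is the function $m$ of the $a$th factor. By Poincaré recurrence, $m_a(x,t)\to\infty$ almost everywhere. □

## 5. Local ergodicity

Consider the full transitive system. Let $\phi$ be an eigenfunction with $|\phi|\le1$, so that $\phi\circ S^t=e^{\mathrm i\lambda|v|t}\phi$. Let $V$ be the neighbourhood of a good point given by the Main Lemma. We claim that for all constants $|z|\le1$,

$$\Big|\operatorname{div}\big((\phi-z)Z_j\big)-\mathrm i\lambda\phi\,\frac{\langle v,e_j\rangle}{|v|}\Big|\le|\phi-z|\,b\,dx+2\kappa.\tag{5.1}$$

To see this, apply (4.2) to $A_T^\ell g-z$, where $|g|\le1$. The neutral part of $Z_j^\ell$ is $\langle v,e_j\rangle|v|^{-2}X$, and $XA_Tg=\mathrm i\lambda|v|A_Tg+O(1/T)$. Let $\ell\to\infty$ and then $T\to\infty$, using Lemma 4.8 and the mean ergodic theorem. Finally let $g\to\phi$ in $L^2_{\rm loc}$.

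We use three standard facts from [A-F-P(2000)], Chapters 2 and 3.

* A finite measure on $\mathbb R^n$ that vanishes on a Borel set has zero $(n-1)$-dimensional density at $\mathcal H^{n-1}$-almost every point of that set.
* A function of bounded variation has one-sided traces on any $C^1$ hypersurface, and the part of its gradient carried by the hypersurface is given by their difference.
* Such a function is differentiable in the $L^1$ sense almost everywhere.

**LEMMA 5.2.** *Let $(y,p)\in\mathbb R^n\times\mathbb R^k$ be local coordinates, with $k\ge0$. Let $Y_1,\dots,Y_n$ be measurable fields tangent to the slices $p={\rm const}$, with $|Y_j-\partial/\partial y_j|\le\epsilon(n)$ for a suitably small $\epsilon(n)$. Suppose that $|\psi|\le1$, and that $|\operatorname{div}((\psi-z)Y_j)|\le\sigma$ for all $|z|\le1$, where $\sigma$ is a finite measure. Then $|\partial\psi/\partial y_j|\le C\sigma$.*

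*Proof.* First let $k=0$. Take a ball $O$ of radius $\delta$, let $z$ be the mean of $\psi$ on it, and put $s=2n/(2n-1)$. The Nečas–Bogovskii inequality ([Ga(2011)], Section III.3) states that
$$\|\psi-z\|_{L^s(O)}\le C\|\nabla\psi\|_{W^{-1,s}(O)}.$$
The norm on the right is dual to $\|\nabla\varphi\|_{2n}$ on $W_0^{1,2n}(O)$. We have
$$\partial_j\psi=\operatorname{div}\big((\psi-z)(\partial_j-Y_j)\big)+\operatorname{div}\big((\psi-z)Y_j\big),$$
and $\|\varphi\|_\infty\le C\delta^{1/2}\|\nabla\varphi\|_{2n}$. Hence
$$\|\psi-z\|_s\le C\epsilon\|\psi-z\|_s+C\delta^{1/2}\sigma(O).$$
Absorbing the first term gives $\int_O|\psi-z|\le C\delta\,\sigma(O)$. So the mollification of $\psi$ at scale $\delta$ has gradient at most $C\delta^{-n}\sigma(O)$ at the centre of $O$. Let $\delta\to0$.

For $k>0$, slice as for functions of bounded variation. On almost every slice the divergences of $\psi Y_j$ and $Y_j$ are finite measures, and their total variations integrate over $p$ to at most $C\sigma$. Apply the case $k=0$ on each slice and integrate. □

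A smooth change of coordinates, or of the volume density, only replaces $\sigma$ by $C(\sigma+dx)$.

**LEMMA 5.3.** *Let $\Sigma\subset V$ be a positive $C^1$ hypersurface on which $\phi$ has one-sided traces. Then the two traces agree $\mathcal H$-almost everywhere.*

*Proof.* The measure $(1+b)dx+\kappa$ vanishes on $\Sigma$. So at almost every $x\in\Sigma$ it has zero $(2d-1)$-dimensional density. By Lemma 2.3 we may also assume that $x$ has a nonsingular future, so that the $Z_j$ are continuous at $x$.

Blow up (5.1) at $x$. The limit of $\phi$ equals the two traces on the two sides of $T_x\Sigma$, and it is invariant under the constant fields $Z_j(x)$. One of these fields is transversal to $\Sigma$. Otherwise $\xi$ would lie in the Lagrangian space $\Lambda^+(x)$, where $\mathcal Q\le0$. □

**THEOREM 5.4.** *If $x_0$ is good in both time directions, then near $x_0$ the function $\phi$ is almost everywhere constant, and $\lambda\phi=0$.*

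*Proof.* The operator $B^++B^-$ has kernel $\mathbb Rv$. So the stable fields $Z_j$, their unstable analogues and the radial field $(0,v)$ span the tangent space at $x_0$. All of them are continuous at $x_0$, and $\phi$ is invariant along the radial field.

By (5.1) and Lemma 5.2, $\phi$ has bounded variation near $x_0$, and the singular part of its gradient is carried by countably many positive or negative hypersurfaces. Lemma 5.3 and its reverse show that this part vanishes. Thus $\phi\in W^{1,1}$.

Let $x$ be a point where $\phi$ is $L^1$-differentiable, the fields are continuous, $b$ has a Lebesgue point, and $\kappa$ has zero Lebesgue density. Almost every point qualifies. Blowing up (5.1) with $z=\phi(x)$ gives $Z_j\phi=\mathrm i\lambda\phi\langle v,e_j\rangle/|v|$ at $x$. The same holds for the unstable fields. Therefore
$$d\phi=\mathrm i\lambda\phi\,\vartheta,\qquad\vartheta=\langle v,dq\rangle/|v|.$$
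Exterior differentiation gives $\lambda\phi\,d\vartheta=0$. Since $d\vartheta$ vanishes nowhere, $\lambda\phi=0$ and $d\phi=0$. □

## 6. Avoiding a cylinder

From now on the billiard is transitive, and we assume the Main Theorem in all dimensions less than $d$.

Let $I$ be a non-transitive set of visible cylinders. Some visible cylinder is not in $I$, so $\mathbf Q_I\setminus\overline{\mathbf Q}$ contains a small ball. Fix a smooth nonzero function $g_I(q)\ge0$ supported in this ball, and let $\bar g>0$ be its mean over $\mathbf Q_I$. We always place the transparent walls away from the ball. In this section and the next, $\lambda=0$ in all time averages.

**LEMMA 6.1.** *The flow $S_I^t$ is ergodic on $M_p$ for almost every $p$. Moreover, there is a finite set $\Gamma_I\subset E_0\setminus\{0\}$ such that $\lim A_Tg_I>0$ almost everywhere on $M_p$ whenever $\langle\gamma,v_0\rangle\ne0$ for all $\gamma\in\Gamma_I$.*

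*Proof.* The torus $\mathbb T_0=E_0/(E_0\cap\mathcal L)$ acts on $M_p$ by translations that commute with the flow. Each $E_0+E_a$ is an intersection of lattice subspaces, so $\mathcal L_a=E_a\cap(\mathcal L+E_0)$ is a lattice in $E_a$. Thus $\prod E_a/\mathcal L_a$ finitely covers $\mathbb T^d/\mathbb T_0$.

The flow on $M_p/\mathbb T_0$ is therefore a quotient of a product of transitive cylindric billiards of lower dimension. By the inductive hypothesis it is weakly mixing.

Let $\phi\neq0$ be an invariant function on $M_p$ that transforms under $\mathbb T_0$ by the character $e^{2\pi\mathrm i\langle\gamma,\cdot\rangle}$. Its modulus is constant, and if $\gamma=0$ then $\phi$ itself is constant. Let $\phi'$ be obtained from $\phi$ by reversing all the $v_a$, keeping $v_0$. Then $\phi'\bar\phi$ descends to $M_p/\mathbb T_0$, where it is an eigenfunction with frequency $4\pi\langle\gamma,v_0\rangle$. Hence $\langle\gamma,v_0\rangle=0$. This proves the first assertion.

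For the second, expand $g_I=\sum g_\gamma$ in the characters of $\mathbb T_0$. By smoothness, $\sum\|g_\gamma\|_\infty<\infty$. The time average of $g_0$ is $\bar g$, and that of $g_\gamma$ vanishes if $\langle\gamma,v_0\rangle\ne0$. Choose $\Gamma_I$ so that the norms of the remaining nonzero modes add up to less than $\bar g$. □

Fix a smooth $\chi:\mathbb R\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\bar g/2,\infty)$. Near an $I$-good point put $\chi_T^\ell=\chi(A_T^\ell g_I)$. For every stable field of $I$,

$$\chi_T^\ell\to1,\qquad Z^\ell\chi_T^\ell\to0\qquad\text{boundedly a.e., as }\ell\to\infty\text{ and then }T\to\infty.\tag{6.2}$$

The first limit follows from Lemma 6.1. For the second, Lemma 4.8 handles $Z'$. The derivative along the neutral part is a bounded combination of the time averages of $\langle\nabla g_I,v_a\rangle$ and of $\langle\nabla g_I,e\rangle$, $e\in E_0$. These functions have mean zero on $M_p$, so their time averages tend to zero.

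**THEOREM 6.3.** *Let $\Sigma\subset\mathbf M$ be a positive $C^1$ hypersurface. For $\mathcal H$-almost every $x\in\Sigma$ the future is nonsingular, the cylinders hit infinitely often form a transitive set, and $x$ is good.*

*Proof.* By Lemma 2.3 and Corollary 3.5, only the middle assertion needs proof. Suppose that it fails. After moving $\Sigma$ forward, we find a non-transitive $I$ and a set $\Sigma'\subset\Sigma$ of positive measure whose orbits are nonsingular and hit only the cylinders of $I$, each infinitely often. We may assume that all points of $\Sigma'$ are $I$-good.

Choose $x_0\in\Sigma'$ such that $\Sigma'$ has positive measure in each of its neighbourhoods, and write $\Sigma=\{h=0\}$. Since $\xi\notin\Lambda^+(x_0)$, some stable field of $I$ has $Zh>0$ at $x_0$. Then $Z^\ell h\ge\epsilon>0$ near $x_0$ for all large $\ell$.

Put $\psi=1-\chi_T^\ell$. Almost every point of $\Sigma'$ lies in $V^\ell$, and there $\psi=1$, because its orbit stays in $\overline{\mathbf Q}$. Let $\varphi\ge0$ be smooth and supported near $x_0$. Integrating (4.2) against $\varphi$ over $\{h>0\}$ gives
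$$\int_{\Sigma'}\varphi\,d\mathcal H\le C\int\big(\psi|\nabla\varphi|+\varphi|Z^\ell\psi|+\varphi\psi b\big)dx+C\int_{\{h>0\}}\varphi\,d\kappa.$$
By (6.2), the first integral on the right tends to zero.

Now multiply $\varphi$ by cutoffs that equal $1$ on $\Sigma$ and whose supports shrink to $\Sigma$. The left side does not change. The last integral tends to zero, since $\kappa$ is finite. Thus $\Sigma'$ is null near $x_0$, a contradiction. □

## 7. Proof of the Main Theorem

If the billiard is not transitive, the length of the velocity component in one summand of a splitting is a nonconstant first integral. So let it be transitive, and keep the inductive hypothesis of Section 6, which is vacuous for $d=2$.

Let $f$ be the indicator of an invariant set. Let $\mathcal F\subset\mathbf M$ be the closed set of points near which $f$ is not almost everywhere constant. It is locally invariant along regular segments. We shall show that it is empty.

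A *piece* is a nonempty relatively open subset of $\mathcal F$, and *generic* refers to Baire category in $\mathcal F$. A submanifold of codimension two does not separate a ball, so it contains no piece. Negligible sets are therefore meagre in $\mathcal F$. If a piece lies in an analytic hypersurface, then it is open in that hypersurface and $f$ jumps across it. We call such a piece *smooth*.

**1. On every smooth piece, $\mathcal Q(\xi)=0$.** A positive smooth piece contains a good point by Theorem 6.3, and the jump of $f$ near that point contradicts Lemma 5.3. Negative pieces are excluded by time reversal.

By Lemma 2.3, it follows that generic points of $\mathcal F$ have nonsingular orbits. It also follows that the characteristic vector of a smooth piece has zero energy along every regular segment.

**2. Hyperplane pieces.** Suppose that a piece is an open subset of $\{\langle\gamma,v\rangle=0\}$, where $\gamma\ne0$. Suppose also that its next, or its previous, collision is a regular one with $C_i$. We claim that $\gamma\perp L_i$.

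Indeed, $\xi=(\gamma,0)$ is neutral by step 1. So $P_i\gamma$ is a multiple of $P_iv$ for an open set of $v\in\gamma^\perp$. If $P_i\gamma\ne0$, then $P_i$ maps both $\gamma^\perp$ and $\gamma$ into one line, contrary to $\dim L_i\ge2$.

In particular, the equation $\langle\gamma,v\rangle=0$ persists through the collision.

**3. The eventual sub-billiards.** For a set $I$ of visible cylinders, let $\mathcal B_I^+$ consist of the points whose forward orbit, as long as it is regular, hits only cylinders of $I$. This set is closed. Define $\mathcal B_I^-$ by time reversal.

Start with an arbitrary piece. Consider its subpieces $\mathcal P$, times $T^+\ge0$ and sets $I$ such that $S^{T^+}$ is regular on $\mathcal P$ and $\mathcal P^+=S^{T^+}\mathcal P\subset\mathcal B_I^+$. Choose these data with $I$ minimal.

A generic point of $\mathcal P^+$ then hits every cylinder of $I$ infinitely often. Otherwise the nonsingular points that miss some $C_i$, $i\in I$, after a fixed time would be dense in a subpiece. Flowing forward and using closedness, we could then remove $i$ from $I$.

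After shrinking $\mathcal P$, we obtain in the same way $\mathcal P^-=S^{-T^-}\mathcal P\subset\mathcal B_{I'}^-$ for the past.

Neither $I$ nor $I'$ is transitive. Otherwise, by Corollary 3.5, the orbit of a generic point would contain a point of $\mathcal F$ that is good in both directions, contradicting Theorem 5.4. Hence generic points of $\mathcal P^+$ are $I$-good, and generic points of $\mathcal P^-$ are $I'$-good for the past.

Take a neighbourhood $V$ of an $I$-good point of $\mathcal P^+$, as in Section 4, with $\mathcal F\cap V\subset\mathcal P^+$. Then

$$A_T^\ell g_I=0\quad\text{on }\mathcal F\cap V^\ell.\tag{7.1}$$

This holds at nonsingular points, which are dense in $\mathcal F$, and extends by continuity. In particular, $\mathcal F\cap V$ has Lebesgue measure zero, by Lemma 6.1.

The function $\psi=(f-z)\chi_T^\ell$ is smooth on $V^\ell$, since $f$ is locally constant off $\mathcal F$ and $\chi_T^\ell$ vanishes near $\mathcal F$. By (4.2) and (6.2), every stable field of $I$ therefore satisfies

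$$|\operatorname{div}((f-z)Z)|\le2(b\,dx+\kappa)\qquad(|z|\le1).\tag{7.2}$$

The same holds for the unstable fields of $I'$ near $\mathcal P^-$. We transport those fields, together with $\Lambda^-$ and their measure $\kappa^-$, to $V$ by $S^{T^++T^-}$.

The measure $\kappa^-$ is absolutely continuous with respect to $\mathcal H$ and is carried by positive hypersurfaces. As $\mathcal P^+\subset\mathcal B_I^+$, Theorem 6.3 gives $\kappa^-(\mathcal F)=0$. Symmetrically, $\kappa(\mathcal F)=0$. Thus the right-hand sides of (7.2) and of its unstable analogue both vanish on $\mathcal F$.

**4. Some subpiece of $\mathcal P^+$ is a union of open subsets of level sets $M_p$.** Here $p$ denotes the first integrals of $S_I^t$.

Let $\mathcal K(x)$ be the space of vectors in $\mathcal N_I\times\{0\}$ that $DS^{-T^+-T^-}$ maps into $\mathcal N_{I'}\times\{0\}$. It is the kernel of a matrix depending analytically on $x\in V$. Monotonicity of $\mathcal Q$ gives
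$$\Lambda^+\cap\Lambda^-=(\mathcal N_I\times\{0\})\cap\Lambda^-=\mathcal K.$$
Indeed, a vector in $\Lambda^+\cap\Lambda^-$ has $\mathcal Q=0$ at both ends, and the kernels of $B^+$ and $B^-$ there are $\mathcal N_I$ and $\mathcal N_{I'}$.

Suppose first that $\mathcal F\cap V$ lies in the proper analytic set where $\dim\mathcal K$ is not minimal. Then it contains a smooth piece. By step 1, at the $I$-good points of this piece $\xi\in\mathcal N_I\times\{0\}$, and by density this holds everywhere on it. So the piece is tangent to $\ker dp$, as required.

Otherwise $\dim\mathcal K$ is constant near some generic point $x_0\in\mathcal F\cap V$. We have
$$\Lambda^+\subset\ker dp\subset\mathcal K^\omega=\Lambda^++\Lambda^-,$$
and therefore $\ker dp=\Lambda^++(\Lambda^-\cap\ker dp)$.

The restriction of $dp$ to $\Lambda^-$ has the constant rank $\dim\mathcal N_I-\dim\mathcal K\le d-1$. Choose that many components of $p$ whose differentials are independent on $\Lambda^-(x_0)$, and include them among the functions $\phi_j$ that define the unstable fields. Near $x_0$ the resulting fields annihilate all of $p$. As the remaining $\phi_j$ vary, their values at $x_0$ span $\Lambda^-\cap\ker dp$.

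Together with the stable fields, we thus have a frame of $\ker dp$ that is continuous at $x_0$ and satisfies (7.2) or its analogue. By Lemma 5.2, the derivatives of $f$ along the level sets of $p$ are bounded by a measure that vanishes on $\mathcal F$. These derivatives are supported on $\mathcal F$, so they are zero. Hence $f$ is a function of $p$ near $x_0$, which proves the assertion.

**5. Conclusion.** Consider one of the level sets found in step 4. By (7.1), a subset of $M_p$ of positive measure has $A_Tg_I=0$ for all $T$. Lemma 6.1 gives $\langle\gamma,v\rangle=0$ for some $\gamma\in\Gamma_I$.

As $\Gamma_I$ is finite, a subpiece of $\mathcal P^+$ is an open subset of one such hyperplane. By step 2, the same equation holds on the corresponding subpiece of $\mathcal P$.

Let $\mathcal V$ be the finite union of the hyperplanes $\gamma^\perp$, over all non-transitive $I$ and all $\gamma\in\Gamma_I$. We have shown that every piece meets the closed set $\mathbf Q\times\mathcal V$. Hence $\mathcal F\subset\mathbf Q\times\mathcal V$. Since $\mathbf Q$ is connected, $f$ depends on $v$ only.

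If $\mathcal F$ is not empty, it therefore contains a piece $\mathbf Q\times O$, with $O$ open in some $\gamma^\perp$. The normals to a visible cylinder $C_i$ fill an open subset of the unit sphere of $L_i$, and $\dim L_i\ge2$. So some points of this piece have a regular next or previous collision with $C_i$. By step 2, $\gamma\perp L_i$ for every visible $C_i$, which contradicts transitivity. Thus $\mathcal F=\emptyset$, and the flow is ergodic.

By ergodicity, almost every orbit hits every visible cylinder infinitely often in both time directions. So almost every point is good in both directions, by Corollary 3.5. An eigenfunction has constant modulus, so Theorem 5.4 shows that its frequency is zero. This is weak mixing.

Finally, $m(x,t)/t$ has a positive limit almost everywhere. By (4.3), the transversal vectors of $\Lambda^+$ give $d-1$ negative Lyapunov exponents. By time reversal there are $d-1$ positive ones. The induction is complete. □

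*Proof of Corollary 2.* With the metric $\sum m_i|dq_i|^2$, the reduced system is a cylindric billiard in the space $\mathcal Z$ of zero total momentum ([Sim(2002)], Section 2.4). The base space $L_{ij}$ consists of the vectors with components $a/m_i$ and $-a/m_j$ at the balls $i$ and $j$, where $a\in\mathbb R^\nu$. The spaces $L_{ij}$ along the edges of a connected graph are transitive in $\mathcal Z$. So it suffices to show that the graph of visible pairs is connected.

Delete the invisible cylinders, and let $\mathbf Q'\supset\mathbf Q$ be the resulting component. The set $\partial\mathbf Q\cap\mathbf Q'$ consists of corner points and has codimension at least two. Hence $\mathbf Q$ is dense in $\mathbf Q'$. If the graph were disconnected, $\mathbf Q'$ would be invariant under translating one class of balls. Such a translation can make two balls overlap, a contradiction. □

*Proof of Corollary 1.* Let the centres range over $\prod_k[0,b_k]$, and let $r$ be the radius. Unfold the box to the torus $\prod_k\mathbb R/2b_k\mathbb Z$, and let $G$ be the group of coordinate sign changes. Two balls overlap exactly when
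$$\operatorname{dist}(q_i,gq_j)<2r\quad\text{for some }g\in G.$$
In the mass metric these sets are spherical cylinders with lattice generator spaces $\{q_i=gq_j\}$. So the flow in the box is a quotient of a cylindric billiard on the component $\mathbf Q$ that contains the given one. We check that $\mathbf Q$ is transitive.

The spaces $L_{ij}$ along the edges of the collision graph are visible. They span $\mathcal Z$ and have a connected non-orthogonality graph.

Fix a coordinate $k$, and translate a configuration in that direction until some ball $i$ touches a wall. The reflection of the $k$th coordinate of ball $i$ permutes the cylinders and fixes a point of $\mathbf Q$. It therefore preserves $\mathbf Q$, and the reflected image of $L_{ij}$ is visible for every edge $ij$. Since $\nu\ge2$, this image is not orthogonal to $L_{ij}$. It contains a vector whose total momentum is the $k$th unit vector. As $k$ varies, we obtain a transitive family.

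If the configuration space is connected, the collision graph is invariant under permutations of the balls. It has an edge, by the density argument of the previous proof. So it is complete. □

## 8. Concluding remarks

1. For a non-transitive billiard, the proof of Lemma 6.1 applies to the set $I$ of all visible cylinders. It shows that the ergodic components are the level sets of $v_0$ and the $|v_a|$.

2. Theorem 6.3, applied to the forward images of the singularities, gives the Chernov–Sinai Ansatz for every transitive cylindric billiard. Here the Ansatz is a consequence of the method and not a hypothesis.

3. The common radius and the shape of the box are needed for the unfolding in Corollary 1. Balls of different radii in a box, and general polyhedral containers, are not covered. In a general polyhedron a single ball performs a polyhedral billiard, for which the contraction (4.3) fails.
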